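\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{definition*}{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\End}{End}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}

\begin{document}

\title[Supersingular reduction in the optimal range]{Supersingular reduction over function fields in the optimal range with applications to quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
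We count the embeddings of a quadratic maximal order into a given quaternion order of square-free level over $\F_q(T)$. The estimate is uniform in both orders, and its error term is the square root of the main term up to a factor that is negligible when the fixed odd $q$ is large. It follows that for $q$ large in terms of $\epsilon$, every supersingular Drinfeld module modulo $P$ has a lift with complex multiplication by any large admissible discriminant $D$ with $|D|\geq|P|^{2+\epsilon}$. The exponent $2$ is best possible. The previous exponent, which comes from the Lindel\"of bound, was $4$. We also obtain the local to global principle for definite ternary forms of square-free discriminant in the optimal range. The proof compares the given order with a generic one by vanishing cycles. These can have very large support, but the support falls into pieces that Frobenius permutes without fixing any.
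\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lifting supersingular curves: History}

This paper is about the function field form of the following question.

\emph{How large must $D$ be, in terms of $p$, for every supersingular elliptic curve in characteristic $p$ to have a lift with complex multiplication of discriminant $-D$?}

Here $-D$ is a negative fundamental discriminant and $p$ is inert in $\mathbb{Q}(\sqrt{-D})$. For fixed $p$, all large $D$ will do. This was shown by Michel \cite{Mi} and by Elkies, Ono and Yang \cite{EOY}. The dependence on $p$ was made explicit later.

\begin{thm}[Liu--Masri--Young \cite{LMY}]
The reduction map from curves with complex multiplication of discriminant $-D$ to supersingular curves modulo $p$ is onto if $D\gg_\epsilon p^{18+\epsilon}$.
\end{thm}

The two sets have about $D^{1/2}$ and $p/12$ elements, so the exponent cannot be less than $2$. It would equal $2$ if the map behaved like a random one.

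Bounds for L-functions do not reach this far. Gross's formula \cite{Gr} expresses the sum of the squared errors, over all fibres of the map, through central L-values. The Lindel\"of hypothesis bounds that sum by $D^{1/2}(pD)^{\epsilon}$. Discarding all fibres but one leaves an error of about $D^{1/4}$ against a main term of about $D^{1/2}/p$, and so gives the exponent $4$. The same loss separates what the Riemann hypothesis gives for the least prime in a progression from what is believed.

The question is also one about ternary quadratic forms, since a lift corresponds to an endomorphism of trace $0$ and norm $D$. For a fixed definite form, Duke and Schulze-Pillot \cite{DS} proved the local to global principle for large square-free $D$. For a varying form of discriminant $\Delta$, the expected number of representations is roughly $(D/\Delta)^{1/2}$, so one would like the principle to hold once $D\geq\Delta^{1+\epsilon}$.

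We turn to function fields. Let $q$ be an odd prime power, $A=\F_q[T]$, $k=\F_q(T)$ and $|D|=q^{\deg D}$. A form over $A$ is \emph{definite} if it is anisotropic over $k_\infty=\F_q((T^{-1}))$. Write $r_Q(D)$ for the number of representations of $D$ by $Q$. The Lindel\"of bound is available here, and for a fixed form it gives the following.

\begin{thm}[Altu\u{g}--Tsimerman \cite{AT}]
Let $q\equiv1\pmod 4$ be prime and let $Q$ be a definite ternary form over $A$. If $D$ is square-free and prime to $\operatorname{disc}Q$, and their degrees have the same parity, then $r_Q(D)$ differs from its genus average by $O_{Q,\epsilon}(|D|^{1/4+\epsilon})$.
\end{thm}

Elliptic curves are replaced by Drinfeld $A$-modules of rank two. Call a nonconstant square-free $D\in A$ \emph{imaginary} if it is not a square in $k_\infty$, and let $h(D)$ be the class number of $\Oo_D=A[\sqrt D]$. There are $h(D)$ Drinfeld modules over $\bar k$ with endomorphism ring $\Oo_D$, up to isomorphism. Let $P$ be a prime of $A$ that does not split in $\Oo_D$. Reduction at a fixed place of $\bar k$ above $P$ sends these modules to supersingular ones.

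\begin{thm}[El-Guindy--Masri--Papanikolas--Zeng \cite{EMPZ}]\label{empz}
Let $D$ be irreducible of odd degree, and let $P$ be inert of degree at least $3$. The reduction map is onto if $|D|\gg_{q,\epsilon}|P|^{4+\epsilon}$.
\end{thm}

This is the best range we know of. For equidistribution of CM points at a fixed level over general function fields, see Saettone \cite{Sae}.

\subsection{Statement of results}

We obtain the exponent $2$ when $q$ is large. The main theorem is most easily stated on the projective line, where $\infty$ plays no special role.

Let $B$ be a quaternion division algebra over $k$, and let $\Aa$ be a hereditary $\Oo_{\PP^1}$-order in $B$. Thus at each place $x$, the order is either maximal or an Eichler order of level $x$. The \emph{level} $N$ is the reduced divisor of places where $\Aa$ is not locally a matrix algebra. Put $\delta=\deg N\geq2$ and $|x|=q^{\deg x}$. For $x\in N$, let $\varepsilon_x=1$ if $B$ splits at $x$ and $\varepsilon_x=-1$ otherwise.

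Let $f\in H^0(\PP^1,\Oo(2g+2))$ have simple zeros. The curve $y^2=f$ has genus $g$. Let $h$ be the number of rational points on its Jacobian, and let $\chi(x)$ be $1$, $-1$ or $0$ according as $x$ splits, is inert or ramifies in it. A superscript $0$ denotes elements of trace zero. Put
\begin{align*}
r_{\Aa}(f)&=\#\{v\in H^0(\PP^1,\Aa^0(g+1)) : v^2=f\},\\
\mathfrak r(f)&=(q-1)(q^2-1)\,h\prod_{x\in N}\frac{1+\varepsilon_x\chi(x)}{|x|+\varepsilon_x}.
\end{align*}
The second quantity is the value predicted by the local densities. Unless it vanishes, its size is roughly $q^{g-\delta+3}$.

\begin{thm}[Square-root cancellation]\label{main}
For every odd $q$, and all $\Aa$ and $f$ as above with $\delta\leq g+1$,
\[|r_{\Aa}(f)-\mathfrak r(f)|\leq 2^{17(g+1)}q^{(g-\delta)/2+3}.\]
\end{thm}

For a supersingular module $\phi$ modulo $P$, let $w_\phi=\#\operatorname{Aut}(\phi)/(q-1)$. Let $N_D(\phi)$ be the number of modules with endomorphism ring $\Oo_D$ that reduce to $\phi$.

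\begin{thm}\label{cm}
Let $D$ be imaginary, let $P$ be inert or ramified in $\Oo_D$, and suppose $\deg D>2\deg P$. For every supersingular $\phi$ modulo $P$,
\[\left|N_D(\phi)-\frac{(q^2-1)h(D)}{(|P|-1)w_\phi}\right|\leq 2^{12\deg D}q^3\frac{|D|^{1/4}}{|P|^{1/2}}.\]
\end{thm}

\begin{thm}\label{ternary}
Let $Q$ be a definite ternary form over $A$ whose Gram matrix has square-free determinant $\Delta$. Let $D$ be square-free, prime to $\Delta$ and represented by $Q$ over $k_\infty$, with $\deg D>\deg\Delta$. Then
\[\left|r_Q(D)-\frac{(q^2-1)h(-\Delta D)}{\prod_{P\mid\Delta}(|P|+\varepsilon_P)}\right|\leq 2^{17\deg D}q^3\left(\frac{|D|}{|\Delta|}\right)^{1/4},\]
where $\varepsilon_P=1$ if $Q$ is isotropic over $k_P$ and $\varepsilon_P=-1$ otherwise.
\end{thm}

\begin{cor}\label{range}
Let $0<\epsilon\leq1$ and let $q\geq2^{108/\epsilon}$ be odd. As $\deg D\to\infty$, Theorem \ref{cm} is an asymptotic formula uniformly for $|D|\geq|P|^{2+\epsilon}$, and Theorem \ref{ternary} is one uniformly for $|D|\geq|\Delta|^{1+\epsilon}$. In these ranges the reduction map is onto, and $Q$ represents $D$, as soon as $\deg D$ exceeds an effective constant depending only on $\epsilon$.
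\end{cor}

Neither of the exponents $2$ and $1$ can be lowered; see \S\ref{applications} and \S\ref{example}. There is no condition on the characteristic other than that it be odd, and we have not tried to optimize the constants. For small $q$ our estimates do not improve on Theorem \ref{empz}, and we prove nothing over $\mathbb{Z}$.

We briefly describe the proof. The number $r_{\Aa}(f)$ counts points on an affine intersection of quadrics. We divide its cohomology into major and minor arcs, as in the geometric circle method of Browning and Sawin \cite{BS}. The major arcs give the main term. For generic $(\Aa,f)$ the minor arcs have no cohomology much above the middle degree. We then specialize to the given pair by vanishing cycles. This technique goes back to Katz's appendix to \cite{Ho}. Sawin \cite{S1,S2} developed it for arithmetic over $\F_q[T]$, and the idea of showing that a compactified family is locally a product at its boundary is taken from \cite{S2}.

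In those works the vanishing cycles have small support. Here our bound for the support can have larger dimension than the variety whose points we are counting. It is governed by finitely many nilpotent lines in $B\otimes\overline{\F}_q$, which are akin to the virtual cusps of \cite{S3}. The main point is that, off a curve, this locus is a disjoint union of pieces indexed by these lines. Since $B$ is a division algebra, Frobenius fixes none of them. The cohomology in high degrees may therefore be nonzero, but its trace vanishes.

The paper is organized as follows. In \S\ref{setup} we set up the family of quadrics and recall the cohomological tools. The major arcs are treated in \S\ref{major}, the minor arcs of a generic order in \S\ref{minor}, and the specialization in \S\ref{vanishing}. Theorem \ref{main} is proved in \S\ref{proofmain} and its applications in \S\ref{applications}. We give an example in \S\ref{example}. Appendix \ref{local} contains the deformation theory and may be left for last.

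\section{Quaternion Orders Over Function Fields}\label{setup}

\subsection{Notation}

We keep the notation of Theorem \ref{main} and write $\Fb=\overline{\F}_q$. Coherent cohomology is taken on $\PP^1$, and spaces of sections are also regarded as affine varieties. We write $\Div^e\cong\PP^e$ for the space of effective divisors of degree $e$, and $y_+=\max(y,0)$.

By Tsen's theorem $B$ splits over $\Fb(T)$. Over $\Fb$ there is therefore a rank two bundle $\Ee$, with a marked line in the fibre at each point of $N$, such that $\Aa$ is the sheaf of endomorphisms of $\Ee$ preserving these lines.

Let $\mathcal J\subset\Aa$ be the ideal which is the Jacobson radical at the places of $N$ and the unit ideal elsewhere. Put
\[W=\Aa^0(g+1),\qquad V=\mathcal J^0(g+1),\qquad L=\Oo(2g+2)(-N).\]
Near a geometric point of $N$ with uniformizer $t$, the sections of $W$ and of $V$ are the matrices
\begin{equation}\label{model}
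\begin{pmatrix}Y&X\\ tZ&-Y\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}tY&X\\ tZ&-tY\end{pmatrix}.
\end{equation}
Their squares are $Y^2+tXZ$ and $t(XZ+tY^2)$. So $v\mapsto v^2$ is a quadratic form $V\to L$, nondegenerate away from $N$, with a one-dimensional radical at each point of $N$. Its polar form $\langle v,w\rangle=vw+wv$ maps $W\times V$ to $L$. Put
\[m=g+1-\delta\geq0,\qquad n=\deg L=2m+\delta,\qquad d=m+2.\]
Then $\deg V=n+m$. The space $E=H^0(L)$ has dimension $n+1$.

\begin{lemma}\label{balanced}
We have $H^1(V(-m-1))=0$.
\end{lemma}

\begin{proof}
Write $V=\bigoplus_{i=1}^3\Oo(a_i)$ over $\F_q$. As $B$ has no nonzero nilpotents, squaring gives a nonzero map $\Oo(2a_i)\to L$. So each $a_i\leq n/2$, and hence each $a_i\geq\deg V-n=m$.
\end{proof}

The algebra $\Aa/\mathcal J$ is quadratic \'etale over $N$, and it is split at $x$ exactly when $\varepsilon_x=1$. The class $\gamma\in H^0(W/V)$ of a solution of $v^2=f$ satisfies $\gamma^2=f|_N$. The number of rational $\gamma$ with this property is
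\begin{equation}\label{cosets}
\prod_{x\in N}(1+\varepsilon_x\chi(x))\leq2^\delta.
\end{equation}
If there is none, Theorem \ref{main} is trivial. Until \S\ref{proofmain} we fix one. Let $H$ be the space of $v\in H^0(W)$ with class $\gamma$. It is an affine space under $H^0(V)$, of dimension $n+m+3$, and $v^2-f\in E$ for all $v\in H$.

\subsection{Cohomological tools}\label{tools}

Fix a prime $\ell\nmid q$, an identification $\Ql\cong\mathbb{C}$, and an Artin--Schreier sheaf $\mathcal L_\psi$ for a nontrivial character $\psi$ of $\F_q$. For a complex $C$ of vector spaces, $\|C\|$ is the total dimension of its cohomology. If Frobenius acts, $\tr C$ is the alternating sum of its traces. We use the Grothendieck trace formula and the following results.

\begin{enumerate}
\item[(a)] (Deligne \cite[3.3.4]{De}.) For a function $F$ on a variety over $\F_q$, the Frobenius eigenvalues on $H^i_c$ with coefficients in $\mathcal L_\psi(F)$ have absolute value at most $q^{i/2}$.
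\item[(b)] (Katz \cite[Theorem 12]{Ka}.) If $Y\subset\mathbb A^a_{\F_q}$ is defined by $b$ equations of degree at most $2$, then $\|R\Gamma_c(Y_{\Fb},\Ql)\|\leq3\cdot4^{a+b}$.
\item[(c)] (\cite[1.3.2.3]{La}.) On a vector space of dimension $a$, the Fourier transform $G\mapsto R\mathrm{pr}_{2!}(\mathrm{pr}_1^*G\otimes\mathcal L_\psi)[a]$ preserves ${}^pD^{\leq b}$. Recall that $G\in{}^pD^{\leq b}$ means $\dim\operatorname{supp}\mathcal H^i(G)\leq b-i$ for all $i$ with $\mathcal H^i(G)\neq0$.
\item[(d)] (\cite[XIII]{SGA7}, \cite[Th.\ finitude, 2.16]{SGA45}, \cite[4.4.2]{BBD}.) For a family over a smooth pointed curve, the nearby cycles $\Psi$ and vanishing cycles $\Phi$ commute with proper direct image and smooth pullback. For a constant family of varieties and sheaves, $\Phi=0$. If a sheaf has support of dimension at most $d$ on the generic fibre, then $R^i\Psi$ has support of dimension at most $d-i$.
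\end{enumerate}

\subsection{Twists}

The sheaf of groups $\Aa^\times$ acts by conjugation on $\Aa$, $W$ and $V$, preserving squares. It acts trivially on $W/V$, because $\Aa/\mathcal J$ is commutative. So all these objects, and $H$, can be twisted by an $\Aa^\times$-torsor, while $L$ and $\gamma$ stay the same.

Let $\mathcal M$ be the stack of such torsors whose reduced norm has degree $0$. Over $\Fb$ it is the stack of rank two bundles of degree $\deg\Ee$ with a marked line at each point of $N$. Hence it is algebraic, smooth and geometrically irreducible. A point of an algebraic stack over a field lifts, over the same field, to some smooth chart \cite[Th\'eor\`eme 6.3]{LM}. We may therefore choose a geometrically irreducible variety $S$ over $\F_q$, a smooth map $S\to\mathcal M$, and a point $s_0\in S(\F_q)$ over the trivial torsor. We write $V_s$, $H_s$ and so on for the twists at $s\in S$. After shrinking $S$, we have $H^1(V_s(-m-1))=0$ for all $s$.

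For $(s,\beta)\in S\times E$ put
\[F(v)=v^2-f-\beta,\qquad X_{s,\beta}=\{v\in H_s: F(v)=0\}.\]
The generic $X_{s,\beta}$ has dimension at most $(n+m+3)-(n+1)=d$. We want to count the points of $X_o$, where $o=(s_0,0)$.

\begin{definition*}
A \emph{test curve} is a smooth connected curve $U$ over $\F_q$, with a map to $S\times E$ and a rational point, also written $o$, that maps to $o$.
\end{definition*}

If $\eta$ is a geometric generic point of $U$, a complex $C$ on $S\times E$ gives a Galois equivariant triangle $C_o\to C_\eta\to\Phi(C)$. Here and below, Frobenius means a fixed lift of geometric Frobenius to the decomposition group at $o$.

\subsection{Major and minor arcs}

Say that $\lambda\in E^\vee$ is \emph{defined modulo} an effective divisor $c$ if it kills $H^0(L(-c))$. For $0\leq e\leq m+1$, the pairs $(c,\lambda)$ of this kind with $\deg c=e$ form a vector bundle $\widetilde\Lambda_e$ of rank $e$ over $\Div^e$. Its image $\Lambda_e\subset E^\vee$ is closed. Put $\Lambda_{-1}=\emptyset$.

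If $c,c'$ have degree at most $m+1$, then $\deg(c+c')\leq n+1$, and so
\[H^0(L(-c))+H^0(L(-c'))=H^0(L(-\gcd(c,c'))).\]
Thus each $\lambda\in\Lambda_{m+1}$ has a \emph{denominator}: among divisors of degree at most $m+1$, it is defined modulo exactly the multiples of its denominator.

For a variety $\Lambda$ mapping to $E^\vee$, direct image with compact support gives a complex $K_\Lambda$ on $S\times E$ with stalks
\[R\Gamma_c\bigl(\Lambda\times H_s,\mathcal L_\psi(\lambda(F(v)))\bigr)[2n+2](n+1).\]
Write $K$, $K^+$ and $K^-$ for the cases where $\Lambda$ is $E^\vee$, the \emph{major arcs} $\Lambda_{m+1}$, and the \emph{minor arcs} $E^\vee\setminus\Lambda_{m+1}$. By orthogonality, $K$ is the compactly supported cohomology of the family $X_{s,\beta}$. There is a triangle
\begin{equation}\label{triangle}
K^-\longrightarrow K\longrightarrow K^+,
\end{equation}
and in particular $\#X_o(\F_q)=\tr K^+_o+\tr K^-_o$.

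\section{The Major Arcs}\label{major}

\subsection{The singular series}

\begin{prop}\label{series}
We have
\[\left|\tr K^+_o-\frac{(q-1)(q^2-1)h}{\prod_{x\in N}(|x|+\varepsilon_x)}\right|\leq7\cdot4^g3^\delta q^{d/2}.\]
\end{prop}

\begin{proof}
For an effective divisor $c$ over $\F_q$, let $q^{2\deg c}\rho(c)$ be the number of classes $v$ modulo $V(-c)$ that lift $\gamma$ and satisfy $v^2\equiv f$ modulo $L(-c)$. The function $\rho$ is multiplicative. Let $a=\mu*\rho$ be its M\"obius transform.

If $\deg c\leq m+1$, then $H$ surjects onto the classes modulo $V(-c)$ lifting $\gamma$, by Lemma \ref{balanced}. So the sum of $\psi(\lambda(F(v)))$, over $v\in H(\F_q)$ and rational $\lambda$ defined modulo $c$, is $q^{n+m+3}\rho(c)$. Sorting $\lambda$ by its denominator gives
\[\tr K^+_o=q^d\sum_{\deg c\leq m+1}a(c).\]
Counting modulo $x$ with \eqref{model} and applying Hensel's lemma, we find for $i\geq1$
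\[\rho(ix)=\begin{cases}1+\chi(x)/|x|&\text{if }x\notin N,\ \chi(x)\neq0,\\ 1&\text{if }x\in N,\ \chi(x)\neq0,\\ 1-\varepsilon_x/|x|&\text{if }x\in N,\ \chi(x)=0.\end{cases}\]
If $x\notin N$ and $\chi(x)=0$, then $\rho(x)=1$. The zero vector does not lift, since $f$ has a simple zero, so $\rho(ix)=1-|x|^{-2}$ for $i\geq2$.

The existence of $\gamma$ means that $\chi(x)\in\{0,\varepsilon_x\}$ for $x\in N$. With $y=u/q$, comparison of Euler factors now gives
\[\sum_ca(c)u^{\deg c}=\mathcal P(y)(1-y^2)(1-qy^2)\prod_{x\in N}(1+\varepsilon_xy^{\deg x})^{-1},\]
where $\mathcal P$ is the numerator of the zeta function of the double cover defined by $f$. Since $\mathcal P(1/q)=q^{-g}h$, the value at $u=1$ multiplied by $q^d$ is the stated main term. The series is holomorphic for $|u|<q$. By Weil's theorem it is at most $\frac83\cdot4^g3^\delta$ on the circle $|u|=\sqrt q$. Cauchy's inequality bounds the sum of the coefficients of degree at least $m+2=d$ by $7\cdot4^g3^\delta q^{-d/2}$.
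\end{proof}

\subsection{Specialization and Betti numbers}

\begin{prop}\label{majorphi}
On every test curve $\Phi(K^+)=0$. Moreover
\[\|K^-_o\|\leq21(m+2)4^{8m+3\delta+6}.\]
\end{prop}

\begin{proof}
For $e\leq m+1$, let $K_e$ and $\widetilde K_e$ be the complexes attached to $\Lambda_e\setminus\Lambda_{e-1}$ and $\widetilde\Lambda_e$. Then $K^+$ is a successive extension of the $K_e$.

A point of $\widetilde\Lambda_e$ over $\Lambda_i\setminus\Lambda_{i-1}$ is obtained by adding an arbitrary divisor of degree $e-i$ to the denominator. The maps that express this are proper and bijective on geometric points, so they do not change cohomology. Hence
\begin{equation}\label{filtration}
\widetilde K_e\ \text{ is a successive extension of the }\ K_i\otimes R\Gamma(\PP^{e-i}),\quad 0\leq i\leq e.
\end{equation}
By orthogonality along the fibres of $\widetilde\Lambda_e\to\Div^e$, the complex $\widetilde K_e$ is, up to shift and twist, the compactly supported cohomology of
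\[Y_e=\{(c,v)\in\Div^e\times H_s: F(v)\in H^0(L(-c))\}.\]
Since $H^1(V_s(-e))=0$, this is an affine space bundle over the scheme $Y'_e$ of pairs consisting of $c$ and a solution modulo $V_s(-c)$. Lemma \ref{congruences} shows that the cohomology of $Y'_e$ has no vanishing cycles. So $\Phi(\widetilde K_e)=0$. Induction on $e$ with \eqref{filtration} gives $\Phi(K_e)=0$, and thus $\Phi(K^+)=0$.

Now work at $o$. Divide $\Div^e$ into its $e+1$ affine cells. Over each cell $c$ has a normalized equation, and $Y_e$ is given by $F(v)=cw$ with $w\in H^0(\Oo(n-e))$. These are $n+1$ quadratic equations in at most $2n+m+4$ variables. By \S\ref{tools}(b),
\[\|\widetilde K_{e,o}\|\leq b_0:=3(m+2)4^{3n+m+5},\qquad\text{and also}\qquad\|K_o\|\leq b_0.\]
From \eqref{filtration} we get $\|K_{e,o}\|\leq b_0+\sum_{i<e}(e-i+1)\|K_{i,o}\|$. As $\sum_{j\geq1}(j+1)4^{-j}=7/9$, induction gives $\|K_{e,o}\|\leq\frac92b_04^e$. So $\|K_o^+\|\leq6b_04^{m+1}$, and $\|K^-_o\|\leq7b_04^{m+1}$ by \eqref{triangle}. Finally $3n+2m=8m+3\delta$.
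\end{proof}

\section{The Minor Arcs of a Generic Order}\label{minor}

In this section $s$ is a geometric generic point of $S$. Each $\lambda\in E^\vee$ gives a quadratic form $\lambda(v^2)$ on $H^0(V_s)$. We need to know how often it degenerates.

\begin{lemma}\label{radical}
Let $\mathcal C$ be the variety of pairs $(\lambda,v)$ with $\lambda$ in the minor arcs and $v\in H^0(V_s)$ in the radical of this form. Then $\dim\mathcal C\leq n+2$.
\end{lemma}

\begin{proof}
We drop the subscript $s$. The pairs with $v=0$ have dimension $n+1$.

Let $v\neq0$. Write $v=cv_1$, where $c$ is its zero divisor, $e=\deg c$, and $v_1\in H^0(V(-e))$ has no zero. Let $c'\leq N$ consist of the points where $v_1$ lies in the radical of the fibre, and put $j=e+\deg c'$. Let $V_{c'}\subset V$ be the subsheaf of sections that lie in the radical at each point of $c'$. Then $v_1\in H^0(V_{c'}(-e))$, and \eqref{model} gives an exact sequence
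\[0\longrightarrow v^\perp\longrightarrow V\xrightarrow{\langle v,\cdot\rangle}L(-c-c')\longrightarrow0,\qquad\deg v^\perp=m+j.\]
The vector $v$ is in the radical of $\lambda$ when $\lambda$ kills $\langle v,H^0(V)\rangle$. Since $H^1(V)=0$, these $\lambda$ form a space of dimension $j+h^1(v^\perp)$. Serre duality gives
\[h^1(v^\perp)=h^0(v^\perp(-m-j-2)).\]

Fix $e$ and $c'$. If $h^1(v^\perp)=0$, then $\lambda$ is defined modulo $c+c'$, so $j\geq m+2$. This part of $\mathcal C$ has dimension at most $h^0(V_{c'}(-e))+e+j$. The part where $h^1(v^\perp)>0$ has dimension at most $\dim I+e+j$, where $I$ is the variety of pairs of nonzero sections
\[v_1\in H^0(V_{c'}(-e)),\qquad w\in H^0(V(-m-j-2)),\qquad\langle v_1,w\rangle=0.\]
So it is enough to prove, whenever there are nonzero sections to count, that
\begin{gather}
h^0(V_{c'}(-e))+e+j\leq n+2\qquad\text{if }j\geq m+2,\label{first}\\
\dim I+e+j\leq n+2.\label{second}
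\end{gather}

The quotient of $I$ by the two scalings varies in a projective family over $\mathcal M_{\Fb}$. So both left sides are upper semicontinuous on this irreducible stack, and it suffices to check the inequalities at one of its points.

Take a sum of two line bundles, with each marked line in one of the summands. Then
\[V=\Oo(a)\oplus\Oo(m)\oplus\Oo(b),\qquad a+b=n,\qquad v^2=XZ+\nu Y^2,\]
where $\nu$ is an equation for $N$. Moving one marked line to the other summand changes $a-b$ by $2$. Transferring one unit of degree between the summands changes it by $4$. So we may arrange that $a-b\in\{0,1\}$.

Write $v_1=(c'X,Y,c'Z)$, where $X,Y,Z$ are sections of $\Oo(a-j)$, $\Oo(m-e)$ and $\Oo(b-j)$. The section $Y$ ranges over a space of dimension $y=(m-e+1)_+$, and
\[y+e=\max(m+1,e).\]

We prove \eqref{first}. If $j\leq a$, its left side is
\[(n-2j+2)+y+e+j=n+2-j+\max(m+1,e)\leq n+2.\]
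If $j>a$, then $X=Z=0$. A nonzero section then requires $e\leq m$, and the left side is $m+1+j\leq2m+1+\delta=n+1$.

We prove \eqref{second}. For reasons of degree $w=(X',0,Z')$, and the equation of $I$ is $XZ'+X'Z=0$. Suppose first that $(X,Z)\neq0$. Then $(X,Z)$ and $(X',-Z')$ generate the same line subbundle of $\Oo(a)\oplus\Oo(b)$. The subbundles of degree $i$, if there are any, form a family of dimension $n-2i+1$. The corresponding part of $I$ has dimension at most
\[(n-2i+1)+(i-j+1)+(i-m-j-1)+y=n+1-m-2j+y.\]
Adding $e+j$ and using $y+e\leq m+1+j$ gives at most $n+2$.

If instead $X=Z=0$, then $y+e=m+1$, and $w$ ranges over a space of dimension $n-2m-2j-2$. The total is $n-m-j-1$, which is also at most $n+2$.
\end{proof}

\begin{prop}\label{generic}
There is a test curve for which $\dim X_\eta\leq d$ and $H^i(K^-_\eta)=0$ for all $i>d+1$.
\end{prop}

\begin{proof}
Let $G$ be the direct image with compact support of $\mathcal L_\psi(\lambda(v^2-f))$ along $H_s$, taken over the minor arcs and extended by zero to $E^\vee$. Suppose the radical of $\lambda$ has dimension $\kappa$. Diagonalizing the form shows that the stalk of $G$ at $\lambda$ is zero or is concentrated in degree $n+m+3+\kappa$. By Lemma \ref{radical}, such $\lambda$ form a set of dimension at most $n+2-\kappa$. Hence $G\in{}^pD^{\leq2n+m+5}$.

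The restriction of $K^-$ to $\{s\}\times E$ is the Fourier transform of $G$, shifted by $[n+1]$ and twisted. By \S\ref{tools}(c) it lies in ${}^pD^{\leq n+m+4}$. As $\dim E=n+1$, its generic stalk vanishes above degree $m+3=d+1$.

By constructibility, both required properties hold on a dense open set $\Omega\subset S\times E$. Choose an \'etale map over $\F_q$ from a neighbourhood of $o$ to $\mathbb A^r$, sending $o$ to $0$. The image of the complement of $\Omega$ lies in a hypersurface. For large $b$, the curve $z\mapsto(z,z^b,\dots,z^{b^{r-1}})$ is not contained in that hypersurface. The component through $o$ of its inverse image is the required test curve.
\end{proof}

\section{Vanishing Cycles}\label{vanishing}

Fix a test curve $U$ as in Proposition \ref{generic}, and write $f_u=f+\beta(u)$. We compactify $X\to U$ by
\[\overline X_u=\{[v:\tau]\ :\ v\in H^0(W_u),\quad v\equiv\tau\gamma\bmod V_u,\quad v^2=\tau^2f_u\}.\]
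This family is projective over $U$; it need not be flat. Let $\mathcal F$ be the constant sheaf on $X=\{\tau\neq0\}$, extended by zero. Then
\[\Phi(K)=R\Gamma(\overline X_{o,\Fb},\Phi(\mathcal F)).\]

\subsection{The special locus}

At a geometric point $[v:\tau]$ of $\overline X_o$ we have $v\neq0$. Let $\Nn_v\subset V$ be the image of the map $\Aa\to V$, $\xi\mapsto\xi v-v\xi$. The centralizer of a nonzero element of $\mathfrak{sl}_2$ is the line it spans. So $\Nn_v$ is isomorphic to the quotient of $\Aa^0$ by the line subbundle generically spanned by $v$.

\begin{definition*}
The point $[v:\tau]$ is \emph{special} if $H^1(\Nn_v)\neq0$.
\end{definition*}

By Serre duality, a point is special exactly when some nonzero map $\Aa^0\to\Oo(-2)$ kills $v$. The special points therefore form a closed subset $\Zz\subset\overline X_{o,\Fb}$, stable under Frobenius. The next result is proved in \S\ref{formal}.

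\begin{prop}\label{support}
The complex $\Phi(\mathcal F)$ is supported on $\Zz$.
\end{prop}

On the hyperplane $\tau=0$ the section $v$ is nilpotent. For a line $\mathfrak n$ of nilpotent elements in $B\otimes_k\Fb(T)$, let $\PP_{\mathfrak n}$ be the set of points $[v:0]$ such that $v$ generically spans $\mathfrak n$. These are projective linear spaces, possibly empty, and they are pairwise disjoint.

\begin{lemma}\label{boundary}
The set $\Zz\cap\{\tau=0\}$ is the union of finitely many $\PP_{\mathfrak n}$. Frobenius fixes no line $\mathfrak n$.
\end{lemma}

\begin{proof}
The isomorphism class of $\Nn_v$ depends only on $\mathfrak n$, so the set is a union of spaces $\PP_{\mathfrak n}$. The line $\mathfrak n$ is determined by its kernel, a line subbundle $\mathcal K\subset\Ee$. Let $N'\leq N$ consist of the points where $\mathcal K$ meets the marked line. In a local basis adapted to both $\mathcal K$ and the marked line, the diagonal and lower left matrix entries give an exact sequence
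\[0\longrightarrow\Oo\longrightarrow\Nn_v\longrightarrow\mathcal K^{-1}\otimes(\Ee/\mathcal K)(-N')\longrightarrow0.\]
So $[v:0]$ is special exactly when $\deg\Ee-2\deg\mathcal K-\deg N'\leq-2$.

Suppose two distinct subbundles $\mathcal K_1,\mathcal K_2$ have the same $N'$. The nonzero map $\mathcal K_1\to\Ee/\mathcal K_2$ vanishes on $N'$, so
\[\deg\Ee-\deg\mathcal K_1-\deg\mathcal K_2-\deg N'\geq0.\]
They cannot then both be special. Hence at most $2^\delta$ lines occur.

A line fixed by Frobenius descends to $k$. It would contain a nonzero nilpotent element of the division algebra $B$, which is impossible.
\end{proof}

We have no bound for the dimension of the affine part of $\Zz$. The next lemma makes one unnecessary.

\begin{lemma}\label{pieces}
There is a closed Frobenius stable set $\Zz_0\subset\Zz$ of dimension at most $1$ such that $\Zz\setminus\Zz_0$ is a finite disjoint union of open and closed pieces, which Frobenius permutes without fixing any.
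\end{lemma}

\begin{proof}
A hyperplane section of an irreducible projective variety of dimension at least $2$ is nonempty and connected (apply \cite[III.7.9]{Ha} to the normalization). By Lemma \ref{boundary}, each irreducible component of $\Zz$ of dimension at least $2$ therefore meets exactly one $\PP_{\mathfrak n}$. Let $\Zz_{\mathfrak n}$ be the union of those that meet $\PP_{\mathfrak n}$.

For $\mathfrak n\neq\mathfrak n'$, the projective set $\Zz_{\mathfrak n}\cap\Zz_{\mathfrak n'}$ misses the hyperplane $\tau=0$, so it is finite. Let $\Zz_0$ be the union of these finite sets and of the components of $\Zz$ of dimension at most $1$. The pieces are the nonempty sets $\Zz_{\mathfrak n}\setminus\Zz_0$, and Frobenius permutes them as it permutes the lines $\mathfrak n$.
\end{proof}

\subsection{Vanishing of traces}

\begin{prop}\label{tracezero}
Frobenius has trace zero on $H^i(K_o^-)$ for every $i\geq d+4$.
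\end{prop}

\begin{proof}
By \S\ref{tools}(d), the sheaf $R^b\Psi(\mathcal F)$ vanishes for $b>d$ and has finite support for $b=d$. As $\dim\Zz_0\leq1$, it follows that $H^i(\Zz_0,\Psi(\mathcal F))=0$ for $i\geq d+2$. Also $H^i(\Zz_0,\mathcal F)=0$ for $i>2$. So $H^i(\Zz_0,\Phi(\mathcal F))=0$ for $i\geq d+2$. Proposition \ref{support} and excision give
\[H^i(\Phi(K))\cong H^i_c(\Zz\setminus\Zz_0,\Phi(\mathcal F))\qquad(i\geq d+3).\]
The right side is a direct sum over the pieces of Lemma \ref{pieces}. Frobenius sends each summand to a different one, so its trace is zero.

By \eqref{triangle} and Proposition \ref{majorphi}, we have $\Phi(K^-)\cong\Phi(K)$. Consider the exact sequence
\[H^i(K^-_\eta)\longrightarrow H^i(\Phi(K^-))\longrightarrow H^{i+1}(K^-_o)\longrightarrow H^{i+1}(K^-_\eta).\]
For $i\geq d+3$ its outer terms vanish by Proposition \ref{generic}. This proves the claim.
\end{proof}

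\section{Proof of Theorem \ref{main}}\label{proofmain}

By \S\ref{tools}(a), the eigenvalues of Frobenius on $H^i(K^-_o)$ have absolute value at most $q^{i/2}$. By Proposition \ref{tracezero}, only the degrees $i\leq d+3$ contribute to $\tr K_o^-$. Proposition \ref{majorphi} then gives
\[|\tr K^-_o|\leq21(m+2)4^{8m+3\delta+6}q^{(d+3)/2}.\]
We add Proposition \ref{series} and sum over the classes $\gamma$. By \eqref{cosets}, the main terms add up to $\mathfrak r(f)$. Since $7\cdot4^g3^\delta\leq4^{8m+3\delta+6}$, we obtain
\[|r_{\Aa}(f)-\mathfrak r(f)|\leq2^\delta\cdot22(m+2)4^{8m+3\delta+6}q^{(d+3)/2}\leq2^{17m+7\delta+18}q^{(d+3)/2}.\]
As $\delta\geq2$, the exponent of $2$ is at most $17(m+\delta)=17(g+1)$. Finally $d+3=g-\delta+6$. \qed

\section{Applications to Drinfeld Modules and Quadratic Forms}\label{applications}

In both applications $B$ ramifies at $\infty$, and $\Aa$ is obtained from an $A$-order $R$ by taking the maximal order there. Regard an imaginary polynomial $f$ of degree $2g+1$ or $2g+2$ as a section of $\Oo(2g+2)$. The maximal order at $\infty$ consists of all integral elements, so the condition on $v$ at $\infty$ follows from $v^2=f$. Thus $r_{\Aa}(f)$ counts all $v\in R^0$ with $v^2=f$. Also $h(f)=(1-\chi(\infty))h$, so that
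\begin{equation}\label{affine}
\mathfrak r(f)=(q^2-1)h(f)\prod_{x\in N,\ x\neq\infty}\frac{1+\varepsilon_x\chi(x)}{|x|+\varepsilon_x}.
\end{equation}

\subsection{Proof of Theorem \ref{cm}}

We use two standard facts. First, $R=\End(\phi)$ is a maximal order in the quaternion algebra ramified at $P$ and $\infty$ \cite[\S4]{Ge}. Second, the coarse moduli scheme of rank one Drinfeld $\Oo_D$-modules is the spectrum of the ring of integers of the Hilbert class field \cite[\S8]{Dr}. This scheme is finite \'etale over $\Oo_D$, so reduction is a bijection on isomorphism classes of rank one modules.

It follows that $N_D(\phi)$ is the number of $R^\times$-conjugacy classes of embeddings $\Oo_D\to R$ that act on the tangent space through the chosen place. If $P$ ramifies, every embedding does so. If $P$ is inert, exactly one of the embeddings $\sqrt D\mapsto\pm v$ does. The group $R^\times/\F_q^\times$ has order $w_\phi$, and it acts freely on embeddings because $\Oo_D^\times=\F_q^\times$. Hence
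\[N_D(\phi)=\frac{r_{\Aa}(D)}{(1-\chi(P))w_\phi}.\]
Here $\delta=\deg P+1\leq g+1$. Theorem \ref{main} and \eqref{affine} give the result, because $g\leq(\deg D-1)/2$ and $g+1\leq\frac23\deg D$. \qed

\subsection{Proof of Theorem \ref{ternary}}

Let $R$ be the even Clifford algebra of $(A^3,Q)$, and let $B=R\otimes k$. Since $Q$ is definite, $B$ ramifies at $\infty$. Let $\zeta$ be the product of an orthogonal basis of $k^3$ of determinant $1$. It is central in the full Clifford algebra, and $\zeta^2=-\Delta$. The map $v\mapsto v\zeta$ identifies $k^3$ with $B^0$, and $(v\zeta)^2=-\Delta Q(v)$.

At a prime $P$, choose an orthogonal basis $e_1,e_2,e_3$ of $A_P^3$ with $Q(e_1)$ and $Q(e_2)$ units. The order $R_P$ is generated by $e_1e_2$ and $e_1e_3$. If $P\nmid\Delta$, it is a matrix algebra and $A_P^3\zeta=R_P^0$. If $P\mid\Delta$, the square of $e_1e_3$ is a uniformizer. Then $R_P$ is hereditary with radical $\mathcal J_P=e_1e_3R_P$, and $A_P^3\zeta=\mathcal J_P^0$.

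An element of $R^0$ with square $-\Delta D$ lies in $\mathcal J_P$ for every $P\mid\Delta$, since $R_P/\mathcal J_P$ is reduced. Therefore $r_Q(D)=r_{\Aa}(-\Delta D)$. As $D$ is represented over $k_\infty$, the element $-\Delta D$ is the square of a trace zero element of the division algebra $B\otimes k_\infty$. So it is imaginary.

Here $\delta=\deg\Delta+1\leq g+1\leq\deg D$ and $g\leq(\deg\Delta D-1)/2$. Also $\chi(P)=0$ for $P\mid\Delta$. Theorem \ref{main} and \eqref{affine} give the result. \qed

\subsection{Proof of Corollary \ref{range}}

We need the size of $h$. The following argument is that of \cite[\S3]{AT}, which we repeat in order to have it for all odd $q$.

\begin{lemma}\label{classnumber}
With absolute implied constants, $1/\log(g+2)\ll q^{-g}h\ll\log(g+2)$.
\end{lemma}

\begin{proof}
Suppose the curve has $q^r+1+a_r$ points over $\F_{q^r}$. Then $\log(q^{-g}h)=\sum_ra_r/(rq^r)$. We have $|a_r|\leq q^r+1$ because the curve is a double cover of the line, and $|a_r|\leq2gq^{r/2}$ by Weil's theorem. Use the first bound for $r\leq2\log_qg$ and the second for larger $r$.
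\end{proof}

The places of degree $r$ contribute at most $(1+q^{-r})/r$ to $\sum_{x\in N}1/|x|$, and those of degree above $\log_q\delta$ contribute at most $1$ in all. So $\prod_{x\in N}(1+1/|x|)\ll\log(\delta+2)$. If $\mathfrak r(f)\neq0$, it follows that
\[\mathfrak r(f)\gg q^{g-\delta+3}/\log^2(g+2).\]
In both ranges of the corollary $(2+\epsilon)(\delta-1)\leq2g+2$, which gives $g-\delta\geq\epsilon g/3-2$. By Theorem \ref{main} and the inequality $2\leq q^{\epsilon/108}$,
\[\frac{r_{\Aa}(f)}{\mathfrak r(f)}-1\ll2^{17g}q^{1-\epsilon g/6}\log^2(g+2)\leq q^{1-\epsilon g/108}\log^2(g+2).\]
This tends to $0$ as $g\to\infty$, uniformly in $q$. \qed

The exponent $2$ is best possible. By the mass formula $\sum_\phi w_\phi^{-1}=(|P|-1)/(q^2-1)$ (see \cite[\S1.2]{EMPZ}), there are $\gg_q|P|$ supersingular modules. By Lemma \ref{classnumber}, $h(D)\ll|D|^{1/2}\log(\deg D+2)$. So reduction is not onto when $|D|\leq|P|^{2-\epsilon}$ and $P$ is large.

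\section{An Example}\label{example}

Let $u\in\F_q$ be a non-square, let $P$ be a monic prime of odd degree at least $3$, and put
\[Q(X,Y,Z)=X^2-uY^2+PZ^2.\]
A nonzero value of $X^2-uY^2$ has even degree, and a nonzero value of $PZ^2$ has odd degree. So $Q$ is definite, and it represents no polynomial of odd degree less than $\deg P$. Yet every monic $D$ prime to $P$ is represented over $k_\infty$ and over every completion of $A$. Taking $D$ irreducible of degree $\deg P-2$ shows that the exponent $1$ in Corollary \ref{range} is best possible. For $q$ as in that corollary, every large monic square-free $D$ prime to $P$ with $\deg D\geq(1+\epsilon)\deg P$ is represented.

The example also shows why Lemma \ref{pieces} is needed. Here $\delta=\deg P+1\geq4$ and $\Aa^0\cong\Oo\oplus\Oo(-\delta/2)^2$. Consider the two isotropic lines $X=\pm\sqrt u\,Y$, $Z=0$. For each of them $\Nn_v\cong\Oo\oplus\Oo(-\delta/2)$, so both are special. The corresponding spaces $\PP_{\mathfrak n}$ have dimension $n/2=d+\delta/2-2$. In the range of interest this is far larger than $d$, so no estimate by the dimension of $\Zz$ could succeed. Frobenius exchanges the two spaces.

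\appendix

\section{Local Triviality}\label{local}

We work over $\Fb$. Let $U$ be a test curve and $z$ a uniformizer at $o$. A subscript $U$ denotes an object of the family over $U$. The \emph{constant family} is the product of the fibre at $o$ with $U$.

\subsection{Triviality near a point of the line}

For $x\in\PP^1(\Fb)$, let $\Oo_x^h$ be the henselization of $\PP^1\times U$ at $(x,o)$. Choose a uniformizer $t$ at $x$ and a trivialization of $\Oo(1)$ near $x$.

\begin{lemma}\label{theta}
There are an automorphism $\sigma$ of $\Oo^h_x$ over $U$ and $\sigma$-semilinear isomorphisms
\[\theta_x:(\Aa_U,W_U,V_U)\otimes\Oo_x^h\longrightarrow(\Aa,W,V)\otimes\Oo_x^h\]
with the following properties. They are the identity modulo $z$. They respect the algebra structure, the conjugation action and the class $\gamma$. For some unit $\alpha$, and an indeterminate $\tau$ fixed by $\sigma$,
\[\theta_x(v)^2-\tau^2f=\alpha\cdot\sigma(v^2-\tau^2f_U).\]
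\end{lemma}

\begin{proof}
The $\Aa^\times$-torsor is smooth, so its trivialization at $z=0$ extends over $\Oo_x^h$. This identifies the twisted objects with the untwisted ones. It remains to deal with $f_U=f+\beta$, where $\beta$ is a section of $L$ divisible by $z$.

Suppose that $x\in N$ or $f(x)\neq0$. As $f$ has at most a simple zero, $\beta/f\in z\Oo^h_x$. So $f_U=w^2f$ with $w\equiv1\bmod z$. Take $\sigma=1$, and let $\theta_x$ be the identity on $\Aa$ and multiplication by $w^{-1}$ on $W$. This respects $\gamma$ when $x\in N$. Indeed, either $f(x)=0$ and $\gamma$ vanishes at $x$, or $f(x)\neq0$ and $w\equiv1\bmod t$.

In the remaining case $x\notin N$ and $f(x)=0$. Then $\Aa$ is a matrix algebra near $x$, and both $f$ and $f_U$ are \'etale coordinates relative to $U$. Let $\sigma$ be the automorphism taking $f_U$ to $f$, and let $\theta_x$ apply $\sigma$ to the matrix entries.
\end{proof}

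\begin{lemma}\label{congruences}
Let $Y'_e\to U$ be the scheme of pairs $(c,v)$, where $c\in\Div^e$ and $v$ is a class modulo $V_U(-c)$ that lifts $\gamma$ and satisfies $v^2\equiv f_U$ modulo $L(-c)$. Its compactly supported cohomology has no vanishing cycles at $o$.
\end{lemma}

\begin{proof}
Let $\mathcal Q\to\PP^1\times U$ be the family of affine quadric surfaces defined, in the $V_U$-torsor of lifts of $\gamma$, by the vanishing of $v^2-f_U$ in $L$. A point of $Y'_e$ is a divisor $c$ with a section of $\mathcal Q$ over $c$.

By Lemma \ref{theta}, each $(x,o)$ has an \'etale neighbourhood $D_x$ with two \'etale $U$-maps to $\PP^1\times U$ that agree over $o$. The pullback of $\mathcal Q$ by the first is isomorphic to the pullback of the constant family by the second.

Let $c_0=\sum e_xx$. Through either system of maps, the fibre product over $U$ of the relative divisor spaces $\Div^{e_x}(D_x/U)$ is \'etale over $\Div^e\times U$ at the point above $(c_0,o)$. Near that point the universal divisor maps isomorphically to its image. So, \'etale locally on $\Div^e\times U$, the morphism $\pi:Y'_e\to\Div^e\times U$ is isomorphic over $U$ to that of the constant family. Hence $\Phi(R\pi_!\Ql)=0$. Since $\Div^e$ is proper, the lemma follows.
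\end{proof}

\subsection{Proof of Proposition \ref{support}}\label{formal}

Let $[v_0:\tau_0]\in\overline X_o(\Fb)$, put $\Nn=\Nn_{v_0}$, and suppose $H^1(\Nn)=0$. Vanishing cycles commute with smooth pullback, so we may work on the affine cone over $\overline X$, at the point $(v_0,\tau_0)$. Let $\mathcal R$ be the complete local ring of the cone there, and $\mathcal R'$ that of the constant family. Both are algebras over $\Fb[[z,\tau-\tau_0]]$, and $\mathcal R/z=\mathcal R'/z$.

We shall show that $\mathcal R$ and $\mathcal R'$ are isomorphic as such algebras. By Artin's theorem \cite[Corollary 2.6]{Ar}, two pointed schemes of finite type over a variety, with isomorphic complete local rings over that variety, have a common \'etale neighbourhood over it. We apply this over $U\times\mathbb A^1$, with coordinate $\tau$ on $\mathbb A^1$. The common neighbourhood then identifies $\mathcal F$ with the corresponding sheaf of the constant family. So $\Phi(\mathcal F)$ vanishes at our point, as required.

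Let $R$ be a local Artinian algebra over $\Fb[[z,\tau-\tau_0]]$ with residue field $\Fb$. A local homomorphism $\mathcal R\to R$ is the same as a \emph{solution over $R$}: a section $v$ of $W_U$ on $\PP^1_R$ that lifts $v_0$, has class $\tau\gamma$, and satisfies $v^2=\tau^2f_U$. Likewise $\mathcal R'$ classifies solutions $v'$ for the constant family.

Fix a finite set $\Sigma\subset\PP^1(\Fb)$ containing $N$ and the zeros of $v_0$. Its complement $C$ is affine. Let $\widehat\Oo_x$ be the completed local ring of $\PP^1_{\Fb}$ at $x$, and $\widehat k_x$ its fraction field. A \emph{match} for a solution $v$ over $R$ consists of a solution $v'$ for the constant family, and units $g_x\in\Aa\otimes\widehat\Oo_x\otimes R$ lifting $1$, such that
\[\theta_x(v)=g_xv'g_x^{-1}\qquad\text{for all }x\in\Sigma.\]

\begin{lemma}\label{lift}
Let $J\subset R$ be an ideal of dimension one over $\Fb$, contained in the maximal ideal, and let $v$ be a solution over $R$. Every match for $v$ modulo $J$ lifts to a match for $v$.
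\end{lemma}

\begin{proof}
Lift each $g_x$ arbitrarily and put $w_x=g_x^{-1}\theta_x(v)g_x$. By Lemma \ref{theta}, this is a solution for the constant family over $\widehat\Oo_x\otimes R$, and it lifts $v'$.

Over $C$ the map $\langle v_0,\cdot\rangle:V\to L$ is onto, and its kernel is $\Nn$. As $C$ is affine, $v'$ lifts to a solution $w_C$ on $C_R$. The differences $w_x-w_C$ lie in $J\otimes\Nn\otimes\widehat k_x$. The hypothesis $H^1(\Nn)=0$ says that
\[\bigoplus_{x\in\Sigma}\Nn\otimes\widehat k_x=\Nn(C)+\bigoplus_{x\in\Sigma}\Nn\otimes\widehat\Oo_x.\]

We may change $w_C$ by any element of $J\otimes\Nn(C)$. Replacing $g_x$ by $g_x(1+\xi)$, with $\xi\in J\otimes\Aa\otimes\widehat\Oo_x$, changes $w_x$ by $v_0\xi-\xi v_0$. By the definition of $\Nn$, this is an arbitrary element of $J\otimes\Nn\otimes\widehat\Oo_x$. So we can arrange that $w_x=w_C$ for all $x\in\Sigma$. These sections then glue to a solution on $\PP^1_R$, which together with the $g_x$ is the required match.
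\end{proof}

Let $\mathfrak m$ be the maximal ideal of $\mathcal R$. Over $\mathcal R/(\mathfrak m^2,z)$, the universal solution $v$ has the match $v'=v$, $g_x=1$. We lift this match through a cofinal chain of Artinian quotients of $\mathcal R$ by Lemma \ref{lift}. In the limit we obtain an algebra homomorphism $\mathcal R'\to\mathcal R$ which is the identity modulo $z$ and the squares of the maximal ideals. Its image contains $z$, so it is onto on cotangent spaces, and hence onto.

The proof of Lemma \ref{lift} applies equally with the two families exchanged and $\theta_x$ replaced by its inverse. So there is also a surjection $\mathcal R\to\mathcal R'$. A surjective endomorphism of a Noetherian ring is injective. Both maps are therefore isomorphisms, which completes the proof. \qed

\begin{thebibliography}{EMPZ}

\bibitem[AT]{AT} S. A. Altu\u{g} and J. Tsimerman, \emph{Metaplectic Ramanujan conjecture over function fields with applications to quadratic forms}, Int. Math. Res. Not. (2014), no. 13.

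\bibitem[Ar]{Ar} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BS]{BS} T. Browning and W. Sawin, \emph{A geometric version of the circle method}, Ann. of Math. 191 (2020).

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[Dr]{Dr} V. G. Drinfeld, \emph{Elliptic modules}, Mat. Sb. 94 (1974).

\bibitem[DS]{DS} W. Duke and R. Schulze-Pillot, \emph{Representation of integers by positive ternary quadratic forms and equidistribution of lattice points on ellipsoids}, Invent. Math. 99 (1990).

\bibitem[EMPZ]{EMPZ} A. El-Guindy, R. Masri, M. Papanikolas and G. Zeng, \emph{Equidistribution of Gross points over rational function fields}, arXiv:1905.07001.

\bibitem[EOY]{EOY} N. Elkies, K. Ono and T. Yang, \emph{Reduction of CM elliptic curves and modular function congruences}, Int. Math. Res. Not. (2005), no. 44.

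\bibitem[Ge]{Ge} E.-U. Gekeler, \emph{On finite Drinfeld modules}, J. Algebra 141 (1991).

\bibitem[Gr]{Gr} B. H. Gross, \emph{Heights and the special values of L-series}, in Number Theory (Montreal, 1985), CMS Conf. Proc. 7, 1987.

\bibitem[Ha]{Ha} R. Hartshorne, \emph{Algebraic Geometry}, Springer, 1977.

\bibitem[Ho]{Ho} C. Hooley, \emph{On the number of points on a complete intersection over a finite field}, with an appendix by N. M. Katz, J. Number Theory 38 (1991).

\bibitem[Ka]{Ka} N. M. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. 7 (2001).

\bibitem[La]{La} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

\bibitem[LM]{LM} G. Laumon and L. Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

\bibitem[LMY]{LMY} S.-C. Liu, R. Masri and M. P. Young, \emph{Rankin--Selberg L-functions and the reduction of CM elliptic curves}, Res. Math. Sci. 2 (2015).

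\bibitem[Mi]{Mi} P. Michel, \emph{The subconvexity problem for Rankin--Selberg L-functions and equidistribution of Heegner points}, Ann. of Math. 160 (2004).

\bibitem[Sae]{Sae} F. M. Saettone, \emph{Duke for Drinfeld}, arXiv:2606.21163.

\bibitem[S1]{S1} W. Sawin, \emph{Square-root cancellation for sums of factorization functions over short intervals in function fields}, arXiv:1809.05137.

\bibitem[S2]{S2} W. Sawin, \emph{Square-root cancellation for sums of factorization functions over squarefree progressions in $\F_q[t]$}, arXiv:2102.09730.

\bibitem[S3]{S3} W. Sawin, \emph{A geometric approach to the sup-norm problem for automorphic forms: the case of newforms on $GL_2(\F_q(T))$ with squarefree level}, arXiv:1907.08098.

\bibitem[SGA4$\frac12$]{SGA45} P. Deligne, \emph{Cohomologie \'etale}, Lecture Notes in Math. 569, Springer, 1977.

\bibitem[SGA7]{SGA7} P. Deligne and N. M. Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340, Springer, 1973.

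\end{thebibliography}

\end{document}
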